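\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,stmaryrd,enumitem}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\setenumerate[1]{label=(\arabic*)}
\newcommand{\CA}{\mathcal A}
\newcommand{\CB}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\FO}{\mathsf{FO}}
\newcommand{\FOp}{\mathsf{FO}^+}
\newcommand{\paraL}{\textsf{para-L}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\vec}[1]{\boldsymbol{#1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\wcol}{wcol}
\DeclareMathOperator{\WR}{WReach}
\DeclareMathOperator{\hub}{hub}

\begin{document}
\title{First-Order Properties of Nowhere Dense Structures\\ in Logarithmic Space}
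\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a first-order sentence $\phi$ can be evaluated in a structure of size $N$ from a nowhere dense class in deterministic space $\kappa\log N+f(|\phi|)$. The constant $\kappa$ depends neither on the sentence nor on the class. The same bound holds for counting the tuples that satisfy a first-order formula.

Thus the fixed-parameter tractability of model checking on nowhere dense classes [Grohe, Kreutzer, Siebertz, JACM 2017] can be attained in logarithmic space, and hence in logarithmic parallel time. The best earlier bound of this kind that we know of gives logarithmic parallel time, but not logarithmic space, and only for classes of bounded expansion.
\end{abstract}

\section{Introduction}

\emph{Sparsity} makes first-order logic tractable. Grohe, Kreutzer, and Siebertz \cite{GKS17} proved that on every nowhere dense class, first-order sentences can be evaluated in almost linear time. Among subgraph-closed classes, nowhere denseness is the limit of fixed-parameter tractability \cite{DK09,DKT13}. Grohe and Schweikardt \cite{GS26} recently derived the algorithm from a rank-preserving version of Gaifman's Theorem (see also \cite{DT26}). Dreier, M\"ahlmann, and Toru\'nczyk \cite{DMT26} have since extended fixed-parameter tractability to all monadically dependent graph classes.

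These algorithms store information for every element of the input. The naive algorithm needs far less memory, namely one pointer per variable, but its running time is $N^{O(|\phi|)}$ on inputs of size $N$. Both resources are under control if a problem can be solved in space
\[
  O(\log N)+f(|\phi|)
\]
with a constant in the $O$-term that is \emph{independent of $\phi$}. For computable $f$ this defines the class $\paraL$ \cite{CCDF97,FG03}. Its problems are fixed-parameter tractable, and they also have efficient parallel algorithms.

Much less is known about space than about time. Model checking is in $\paraL$ on graphs of bounded degree \cite{FG03} and on graphs of bounded tree-depth \cite{CF18}. Elberfeld, Jakoby, and Tantau \cite{EJT10} proved a logarithmic-space version of Courcelle's Theorem. The work closest to ours is by Pilipczuk, Siebertz, and Toru\'nczyk \cite{PST18}. For classes of effectively bounded expansion, they constructed circuits of size $f(|\phi|)N^{O(1)}$ and depth $f(|\phi|)+O(\log N)$. This places the problem in $\textsf{para-AC}^1$, a class that contains $\paraL$. Their theorem gives no logarithmic space bound and does not cover nowhere dense classes. We take both steps.

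\begin{theorem}\label{thm:main}
There are a constant $\kappa$ and a deterministic algorithm that, given a finite relational structure $\CA$ and a first-order formula $\phi(x_1,\ldots,x_k)$, computes the number of tuples that satisfy $\phi$ in $\CA$, with the following guarantee. For every nowhere dense class $\CC$ there is a function $f$ such that, for $\CA\in\CC$ of encoding length $N$, the algorithm uses at most
\[
  \kappa\log N+f(|\phi|)
\]
bits of work space. If $\CC$ is effectively nowhere dense, then $f$ can be chosen computable.
\end{theorem}

The case $k=0$ is model checking. The algorithm does not depend on $\CC$, and it needs no decomposition of $\CA$ as part of the input. To the best of our knowledge, the space bound is new even for classes of bounded expansion.

A machine obeying this bound has at most $2^{O(f(|\phi|))}N^{O(1)}$ configurations. Repeated squaring of its transition relation gives part (1) of the following corollary. Part (2) follows with the hardness results of \cite{DK09,DKT13}.

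\begin{corollary}
\begin{enumerate}
\item On every effectively nowhere dense class, first-order model checking is in $\paraL$, and hence in $\textsf{\upshape para-AC}^1$.
\item Suppose that model checking on the class of all graphs is not fixed-parameter tractable, for any function of the parameter. Then a subgraph-closed class of graphs admits model checking in space $O(\log N)+f(|\phi|)$, for some $f$, if and only if it is nowhere dense.
\end{enumerate}
\end{corollary}

The main obstacle is composition. The algorithm of \cite{GKS17} has a number of stages that grows with $\phi$. Even if every stage ran in logarithmic space, composing them would cost $f(|\phi|)\log N$ bits, which is no better than the naive algorithm. For the same reason we cannot store the vertices deleted in the splitter game, or the witnesses of a basic local sentence.

We therefore arrange every recursion so that it keeps \emph{a single vertex} in memory. All other vertices it needs are recomputed from this vertex and from short descriptions. Witnesses of basic local sentences are never stored: we count them modulo small primes.

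The paper has the following structure.
Section~\ref{sec:prel} states the results we use, including two from \cite{GS26}, and sets up the accounting of space.

Section~\ref{sec:dfs} computes depth-first forests in graphs without long paths, with a constant in front of $\log N$ that does not depend on the depth.

Section~\ref{sec:col} shows that a pseudorandom colouring covers a nowhere dense graph by graphs without long paths. This lets us compute short distances.

Section~\ref{sec:order} uses these forests to construct vertex orders with small weak colouring numbers.

Section~\ref{sec:game} describes a version of the splitter game whose positions can be stored and traversed in logarithmic space.

Section~\ref{sec:main} evaluates formulas along this game and proves Theorem~\ref{thm:main}.

Section~\ref{sec:concl} discusses what remains open.

\section{Preliminaries}\label{sec:prel}

We write $[k]=\{1,\ldots,k\}$, and logarithms have base $2$. Graphs are finite, simple and undirected. The length of a path is its number of edges. By $N_r^G(v)$ we denote the set of vertices at distance at most $r$ from $v$ in $G$. The Gaifman graph of a structure joins two distinct elements if they occur together in a tuple of some relation, and distances in a structure refer to this graph. A \emph{coloured graph} is a graph expanded by unary and nullary relations. We always include at least one nullary relation.

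\subsection{Nowhere Dense Classes}

A class of graphs is \emph{nowhere dense} if for every $r$ there is an $s$ such that no member has a subgraph obtained from $K_s$ by replacing the edges with internally disjoint paths of length at most $r$. It is \emph{effectively} nowhere dense if $s$ can be computed from $r$. A class of structures is (effectively) nowhere dense if the class of its Gaifman graphs is.

Let $\preceq$ be a linear order of $V(G)$. A vertex $z$ is \emph{weakly $r$-reachable} from $v$ if it is the $\preceq$-minimum of some path of length at most $r$ from $v$ to $z$. Let $\WR_r^G[v]$ be the set of all such $z$. The \emph{weak colouring number} $\wcol_r(G)$ is the minimum, over all orders, of $\max_v|\WR_r^G[v]|$ \cite{KY03}.

\begin{theorem}[Ne\v{s}et\v{r}il, Ossona de Mendez \cite{NO11}]\label{thm:nd}
Let $\CC$ be a nowhere dense class of graphs and $r\ge1$.
\begin{enumerate}
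\item For every $\epsilon>0$ there is an $n_0$ such that $\wcol_r(G)\le n^\epsilon$ for all $G\in\CC$ with $n\ge n_0$ vertices.
\item There are an $s$ and a function $M$ with the following property. If $G\in\CC$ and $X\subseteq V(G)$ with $|X|>M(m)$, then there are a set $T$ of at most $s$ vertices and $m$ vertices of $X\setminus T$ whose pairwise distances in $G-T$ exceed $r$.
\end{enumerate}
\end{theorem}

For effectively nowhere dense classes these bounds are computable (cf.\ \cite{GKS17}).

\subsection{Rank-Preserving Locality}

The logic $\FOp$ extends $\FO$ by \emph{distance atoms} $\dist(x,y)\le d$. We use the fragments $\FOp[p,q]$ of \cite{GS26}, for $0\le p\le q$, with the function
\[
  \delta(p,q)=(4q)^{q+p},
\]
one of the choices allowed there. A formula of $\FOp[p,q]$ has at most $q-p$ free variables. It is a Boolean combination of ordinary atoms, of distance atoms with $d\le\delta(p,q)$ and, if $p>0$, of formulas
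\[
  \psi,\qquad \exists y\,\psi,\qquad \exists y\,(\dist(x,y)\le d\wedge\psi),
\]
where $\psi\in\FOp[p-1,q]$ and $d\le\delta(p,q)-\delta(p-1,q)$. We have $\FOp[p,q]\subseteq\FOp[p,q']$ for $q\le q'$. An $\FO$ formula of quantifier rank $p$ with at most $q-p$ free variables belongs to $\FOp[p,q]$ once $\forall$ is rewritten as $\neg\exists\neg$.

A formula $\psi(\vec x)$ is \emph{$r$-local} if its truth at $\vec a$ is unchanged by passing to the substructure induced by the elements at distance at most $r$ from $\vec a$. For $\vec a=(a_1,\ldots,a_k)$, let $G_{\vec a,r}$ be the graph on $[k]$ that joins distinct $i,j$ if $\dist(a_i,a_j)\le r$. For $I\subseteq[k]$, let $\vec a_I$ be the subtuple indexed by $I$.

\begin{theorem}[{Grohe, Schweikardt \cite[Theorem 7.1]{GS26}}]\label{thm:GS}
Let $\phi\in\FOp[p,q]$ have free variables $x_1,\ldots,x_k$, where $k\ge1$, and let $r=\delta(p,q)$. For each graph $H$ on $[k]$ one can compute finitely many sentences $\xi^i_H$ and, for each $i$ and each connected component $I$ of $H$, an $r$-local formula $\psi^i_{H,I}(\vec x_I)\in\FOp[p,q]$ such that the following holds.
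\begin{enumerate}
\item Let $\vec a$ be a tuple in a structure $\CA$ and $H=G_{\vec a,r}$. There is at most one $i$ such that $\CA\models\xi^i_H$ and $\CA\models\psi^i_{H,I}[\vec a_I]$ for all $I$. Such an $i$ exists if and only if $\CA\models\phi[\vec a]$.
\item Each $\xi^i_H$ is a Boolean combination of sentences
\begin{equation}\label{eq:basic}
  \exists y_1\cdots\exists y_m\Bigl(\bigwedge_{j<j'}\dist(y_j,y_{j'})>d\ \wedge\ \bigwedge_j\lambda(y_j)\Bigr)
\end{equation}
with $m\le k+p$, $d\le r$ and $\lambda\in\FOp[p-1,q]$. For $p=0$ no such sentences occur.
\end{enumerate}
\end{theorem}

We write $\#\phi(\CA)$ for the number of tuples satisfying $\phi(\vec x)$ in $\CA$. The tuple $\vec x$ is part of the notation. If it is empty, then $\#\phi(\CA)\in\{0,1\}$ is the truth value of $\phi$.

Let $\CA$ be a coloured graph with at least two vertices, and let $w$ be one of them. The coloured graph $\CA\lbag_R w$ is obtained by deleting $w$ and adding two kinds of relations. First, for each relation of $\CA$, we add the relations obtained by fixing some of its arguments to $w$. Second, for each $d\in[R]$, we add the unary relation $\{v\ne w:\dist^{\CA}(w,v)\le d\}$.

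\begin{lemma}[{Removal Lemma \cite[Lemma 9.6]{GS26}}]\label{lem:removal}
Let $\phi(x_1,\ldots,x_k)\in\FOp[p,q]$, where $k\le q-p$ and $\delta(p,q)\le R$. For each $I\subseteq[k]$ one can compute a formula $\phi_I(\vec x_{[k]\setminus I})\in\FOp[p,q]$ such that, whenever $I=\{i:a_i=w\}$,
\[
  \CA\models\phi[\vec a]\iff\CA\lbag_R w\models\phi_I[\vec a_{[k]\setminus I}].
\]
In particular, $\#\phi(\CA)=\sum_{I}\#\phi_I(\CA\lbag_R w)$.
\end{lemma}

\subsection{Accounting for Space}\label{sec:space}

Our machines have a read-only input tape and a write-only output tape. Until the end of Section~\ref{sec:main}, the input is a coloured graph $\CA$ with underlying graph $G$ and vertex set $V=\{0,\ldots,n-1\}$, where $n\ge4$. Unless another order is named, ``least'' refers to the numbering of the vertices.

\emph{All constants hidden by $O$-notation are absolute.} Our procedures have parameters: a number $D$ or $t$ in Sections~\ref{sec:dfs}--\ref{sec:order}, and later a formula $\phi$ and a number $\ell$. The letter $g$ stands for a quantity bounded by a computable function of the parameters, and its value may change between occurrences. A procedure is \emph{light} if it uses space
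\[
  O(\log n)+g\log\log n .
\]
A light procedure remains light if it calls a light subroutine, for instance to read an implicitly given graph. This increases the hidden constant, so we nest such calls only to a fixed depth. Loops are harmless, because they reuse space. Whenever we use a recursion, we count the bits on its stack. By Reingold's Theorem \cite{Rei08}, testing whether two vertices of an undirected graph are connected is light.

We use a standard hashing device (cf.\ \cite{FKS84}). A positive integer of size at most $n^s$ has at most $s\log n$ prime divisors. Hence
\begin{equation}\label{eq:prime}
  \text{it is non-zero modulo one of the first $s\lceil\log n\rceil+1$ primes,}
\end{equation}
and these primes have $O(\log s+\log\log n)$ bits. A \emph{key of order $s$} is a pair $(\pi,Q)$, where $\pi$ is one of the first $s^2\lceil\log n\rceil+1$ primes and $Q$ is a set of at most $s$ residues modulo $\pi$. We identify the key with the vertex set $\{v:v\bmod\pi\in Q\}$. A key of order $g$ occupies $g\log\log n$ bits.

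\begin{lemma}\label{lem:key}
If $P,S\subseteq V$ are disjoint and $|P|+|S|\le s$, then some key of order $s$ contains $P$ and is disjoint from $S$.
\end{lemma}

\begin{proof}
Apply \eqref{eq:prime} to the product of all $|u-v|$ with $u\in P$ and $v\in S$. Let $Q$ consist of the residues of the vertices in $P$.
\end{proof}

\section{Depth-First Forests}\label{sec:dfs}

Let $H$ be a graph with $V(H)\subseteq V$, and let $v\in V(H)$. Let $C_0$ be the connected component of $H$ containing $v$, and let $z_1$ be its least vertex. As long as $z_j\ne v$, let $C_j$ be the component of $H-\{z_1,\ldots,z_j\}$ containing $v$, and let $z_{j+1}$ be the least neighbour of $z_j$ in $C_j$. Such a neighbour exists, because $C_{j-1}$ is connected and $C_j$ is a component of $C_{j-1}-z_j$.

The resulting sequence $z_1,z_2,\ldots,v$ is a path in $H$, which we call the \emph{branch} of $v$. The branch of $z_j$ is $z_1,\ldots,z_j$. Thus the branches are the root paths of a rooted forest $F(H)$, the lexicographic depth-first forest of $H$. We count each vertex among its own ancestors and descendants.

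The vertices of a connected subgraph share their branch up to the first time it meets that subgraph. Hence
\begin{equation}\label{eq:top}
  \text{every connected subgraph of $H$ contains an ancestor of all its vertices.}
\end{equation}

If $H$ has no path on $D$ vertices, then all branches are short. Storing a branch would still cost about $D\log n$ bits. The next lemma avoids this.

\begin{lemma}\label{lem:branch}
There is a light procedure with parameter $D$ that, given $H$ and $v$, either fails or writes down a description of the branch of $v$ with $g\log\log n$ bits. If it succeeds, the branch has at most $D$ vertices, and computing the $i$th one from $v$ and the description is light. It succeeds whenever $H$ has no path on $D$ vertices.
\end{lemma}

\begin{proof}
For a vertex $z$ and a key $K$ containing $v$, let $\mathrm{next}(z,K)$ be the least neighbour of $z$ in the component of $H[K\cap V(H)]$ containing $v$, if there is one. Computing $z_1$ and the function $\mathrm{next}$ is light by Reingold's Theorem.

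The description is a list of keys $K_1,K_2,\ldots$ of order $2D$ with $z_{j+1}=\mathrm{next}(z_j,K_j)$. To obtain $z_i$, start at $z_1$ and apply $\mathrm{next}$ repeatedly, each time overwriting the current vertex. This is a loop, so it is light.

Suppose we have found $K_1,\ldots,K_{j-1}$ and $z_j\ne v$. If $j=D$, we fail. Otherwise we can test membership in $\{z_1,\ldots,z_j\}$ by the loop just described. One more application of Reingold's Theorem, to $H-\{z_1,\ldots,z_j\}$, yields $z_{j+1}$. We search for a key $K_j$ with $\mathrm{next}(z_j,K_j)=z_{j+1}$, and fail if there is none. The depth to which subroutines are nested does not depend on $j$.

Now suppose that $H$ has no path on $D$ vertices. Then $j<D$, and $C_j$ contains a path $P$ from $z_{j+1}$ to $v$ with fewer than $D$ vertices. By Lemma~\ref{lem:key}, some key $K$ of order $2D$ contains $V(P)$ and avoids $z_1,\ldots,z_j$. The component of $v$ in $H[K\cap V(H)]$ lies inside $C_j$ and contains $z_{j+1}$. Therefore $\mathrm{next}(z_j,K)=z_{j+1}$, and the search succeeds.
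\end{proof}

\section{Colourings and Distances}\label{sec:col}

Fix a parameter $t\ge1$, and let
\[
  D=2^{5t},\qquad m=\lceil(\log n)/t\rceil,\qquad b=\lceil5\log n\rceil .
\]
We colour $V$ with strings of $m$ bits, using the small-bias construction of Alon, Goldreich, H{\aa}stad, and Peralta \cite{AGHP92}. Identify the field $\mathbb F$ of order $2^b$ with $\mathbb F_2^b$. An irreducible polynomial for this purpose can be found by exhaustive search in space $O(b)$.

A \emph{seed} is a pair $(\alpha,\beta)\in\mathbb F^2$. It defines $h\colon V\to\{0,1\}^m$, where bit $i$ of $h(v)$, for $0\le i<m$, is the inner product
\[
  \langle\alpha^{vm+i},\beta\rangle\in\mathbb F_2 .
\]
A seed has $O(\log n)$ bits, and $h$ is computable in space $O(\log n)$. For a set $Z$ of at most $t$ colours, let $G_Z=G[h^{-1}(Z)]$. Such a set can be stored in $O(\log n+t)$ bits.

Low tree-depth colourings are usually derived from an order with small weak colouring number (cf.\ \cite{Zhu09}). We have no such order yet. In the next lemma the order appears only in the analysis.

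\begin{lemma}\label{lem:seed}
If $\wcol_D(G)\le n^{1/(8t)}$, then there is a seed such that for every set $Z$ of at most $t$ colours, $G_Z$ has no path on $D$ vertices.
\end{lemma}

\begin{proof}
Fix an order in which every set $W_v=\WR^G_D[v]$ has at most $n^{1/(8t)}$ elements, and choose the seed uniformly at random.

Suppose that $|W_v|-|h(W_v)|\ge4t$. Then there is a forest with $4t$ edges on the set $W_v$, not necessarily a subgraph of $G$, in which the two ends of each edge have the same colour. There are at most $n\cdot(n^{1/(8t)})^{8t}=n^2$ choices of $v$ and the forest.

Fix one choice. The colour equalities form a system of $4tm$ linear equations over $\mathbb F_2$ in the bits of $h$. The equations are independent, because the edges form a forest. Thus every non-trivial linear combination of them has the form $\langle P(\alpha),\beta\rangle=0$, for a non-zero polynomial $P\in\mathbb F_2[X]$ of degree less than $nm$. Moreover,
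\[
  \mathbb E\,(-1)^{\langle P(\alpha),\beta\rangle}=\Pr[P(\alpha)=0]\le nm/2^b\le n^{-3}.
\]
The probability that all equations hold is the average of these expectations over all $2^{4tm}$ linear combinations, including the trivial one. It is therefore at most $2^{-4tm}+n^{-3}\le n^{-4}+n^{-3}$.

As $n^2(n^{-4}+n^{-3})<1$, some seed satisfies $|W_v|-|h(W_v)|<4t$ for all $v$. For this seed, each $W_v$ contains fewer than $5t$ vertices of $G_Z$.

On the other hand, a path on at least $2^j$ vertices has a vertex that weakly reaches $j+1$ of its vertices along subpaths. This follows by induction: delete the minimum of the path and consider the larger side. So a path on $D$ vertices in $G_Z$ would put $5t+1$ vertices of $G_Z$ into one set $W_v$.
\end{proof}

Call a seed \emph{good} if the procedure of Lemma~\ref{lem:branch} succeeds on $G_Z$ and $v$, for all sets $Z$ of at most $t$ colours and all $v\in V(G_Z)$. Searching for a good seed is light, and the search succeeds under the hypothesis of Lemma~\ref{lem:seed}.

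\emph{From now on we assume that a good seed has been stored.} Then all branches of the forests $F(G_Z)$ have at most $D$ vertices. Computing the parent, the least child or the next sibling of a node is light, as we can scan all vertices and inspect their branches.

\begin{lemma}\label{lem:dist}
Given a light membership test for $U\subseteq V$, vertices $u,v\in U$ and a number $r<t$, deciding whether $\dist^{G[U]}(u,v)\le r$ is light.
\end{lemma}

\begin{proof}
As in colour-coding \cite{AYZ95}, a path of length at most $r$ lies in some $G_Z$. We loop over all $Z$ for which $u$ and $v$ lie in the same tree of $F(G_Z)$, and compute their distance in $G_Z[U\cap V(G_Z)]$. All distances are truncated at $t$.

For a node $x$ of this tree, let $B_x$ consist of $u$, $v$ and the ancestors of $x$. Let $V_x$ consist of $B_x$ and the descendants of $x$. Let $T_x$ be the table of distances between the members of $B_x\cap U$ in $G[V_x\cap U]$. We index this table by the symbols $u,v$ and by depths in the tree, so it has $g$ bits. The table of the root contains the answer.

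Cut a path in $G[V_x\cap U]$ between members of $B_x$ at all its vertices in $B_x$. By \eqref{eq:top}, each piece is an edge within $B_x$ or lies in $V_y$ for a single child $y$ of $x$. Hence $T_x$ is the shortest-path closure of the edges within $B_x\cap U$ and of the entrywise minimum of the tables $T_y$, restricted to $B_x$.

We traverse the tree in post-order, storing only the current node. For each of its at most $D$ ancestors we keep the entrywise minimum over the children finished so far. This stack has $g$ bits.
\end{proof}

\section{Orders with Small Weak Colouring Numbers}\label{sec:order}

Fix $r$ with $1\le r<t$. For $v\in V$, let $\hub(v)$ be the union of the branches of $v$ in the forests $F(G_Z)$, over all sets $Z$ of at most $r+1$ colours that contain $h(v)$. Testing $z\in\hub(v)$ is light. We have $|\hub(v)|\le a$, where
\begin{equation}\label{eq:a}
  a=D\cdot2^{m(r+1)},\qquad\text{so that}\qquad \log a\le\frac{r+1}{t}\log n+6t .
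\end{equation}
Applying \eqref{eq:top} to the set of colours of a path, we see that
\begin{equation}\label{eq:hub}
  \text{every path of length at most $r$ from $u$ to $v$ meets $\hub(u)\cap\hub(v)$.}
\end{equation}
This is a form of the 2-hop property of \cite{CHKZ03}. It provides a common hub for two nearby vertices. Later we will need a common hub for an entire ball, and for this we need an order.

Let $V_0=V$ and
\[
  V_{i+1}=\bigl\{z\in V_i:\ z\in\hub(z')\text{ for more than $a^2$ vertices }z'\in V_i\bigr\}.
\]
Double counting gives $|V_{i+1}|\le|V_i|/a$. Hence $V_i$ is empty for $i>\log_a n$. The \emph{level} of $z$ is the largest $i$ with $z\in V_i$. We define $\preceq$ by putting vertices of higher level first and breaking ties by the numbering.

\begin{lemma}\label{lem:order}
Comparing two vertices in $\preceq$ is light. With respect to $\preceq$, every set $\WR^G_r[v]$ has at most $a^{3r}$ elements.
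\end{lemma}

\begin{proof}
We test $z\in V_{i+1}$ recursively, using one vertex register that is shared by all calls. The register holds the argument when a call starts and again when it returns.

The call first tests $z\in V_i$. It then runs through the vertices $z'$ with $z\in\hub(z')$ in increasing order, and counts those in $V_i$ up to $a^2+1$. Before the recursive call for $z'$, it pushes the counter and the index of $z$ in the increasing list of $\hub(z')$. It then overwrites the register with $z'$. After the recursive call, it recovers $z$ from $z'$ and the index, and finds the successor of $z'$.

These steps are light, and their temporary space is released before the next recursive call. The stack has at most $\log_a n+2$ frames of $O(\log a)$ bits each. By \eqref{eq:a}, this is $O(\log n)+g$ bits in total. So computing levels is light.

For the second claim we adapt the usual passage from admissibility to weak colouring numbers (cf.\ \cite{Dv13}). For a vertex $z$ of level $i$, let
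\[
  B(z)=\bigl(\hub(z)\cup\{z'\in V_i:z\in\hub(z')\}\bigr)\setminus\{z\}.
\]
Since $z\notin V_{i+1}$, we have $|B(z)|\le a+a^2$.

We claim that every path of length at most $r$ from $z$ to a vertex $z'\prec z$ meets $B(z)$. Note that $z'\in V_i$. By \eqref{eq:hub}, the path contains some $y\in\hub(z)\cap\hub(z')$. If $y\ne z$, then $y\in B(z)$. If $y=z$, then $z'\in B(z)$. This proves the claim.

Now let $y\in\WR^G_r[v]$, witnessed by a path $P$. If $z\ne y$ lies on $P$, then $y\prec z$. By the claim, $B(z)$ contains a vertex of $P$ that is closer to $y$ along $P$. So $y$ can be reached from $v$ in at most $r$ steps, each leading from a vertex $z$ to a member of $B(z)$. This leaves at most $(a^2+a+1)^r\le a^{3r}$ possibilities for $y$.
\end{proof}

Whenever $S\subseteq V$ has a light membership test, testing $z\in\WR_r^{G-S}[v]$ is light as well. It amounts to applying Lemma~\ref{lem:dist} to $U=\{w\notin S:z\preceq w\}$.

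\section{A Splitter Game with One Pointer}\label{sec:game}

Fix $R,\ell\ge1$. In Section~\ref{sec:main}, $R$ will be determined by the formula and $\ell$ will bound the length of the game. Set
\begin{equation}\label{eq:t}
  \rho=2R,\qquad t=3\rho(\rho+1)\ell .
\end{equation}
Let $\preceq$ be the order of Lemma~\ref{lem:order} for $r=\rho$, and write $W(v)=\WR^G_\rho[v]$. By \eqref{eq:a} and \eqref{eq:t},
\begin{equation}\label{eq:index}
  \ell\cdot\log|W(v)|\le\log n+g .
\end{equation}
So we can afford to store $\ell$ indices into such sets.

\subsection{Positions}

We use the neighbourhood covers and the path-deleting strategy of \cite{GKS17}, with one change. Clusters and paths are defined in $G$ minus the deleted vertices, and not inside the current arena. As a result, testing membership in an arena does not call the membership test of the previous arena.

A \emph{position} is a sequence $\vec c=(c_1,\ldots,c_j)$ of vertices, called \emph{centres}. It determines an \emph{arena} $X_j$ and a set $S_j$ of \emph{deleted} vertices. The empty sequence is a position, with $X_0=V$ and $S_0=\emptyset$. A position of length $j-1$ can be extended by any $c_j\in X_{j-1}$. We then define the \emph{cluster}
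\[
  Y_j=\bigl\{v\in X_{j-1}:c_j\in\WR_\rho^{G-S_{j-1}}[v]\bigr\}.
\]
For each $i<j$ we have $c_j\in Y_i$. So $G-S_{i-1}$ contains a path of length at most $\rho$ from $c_j$ to $c_i$. By Lemma~\ref{lem:key}, there is a key of order $|S_{i-1}|+\rho+1$ that avoids $S_{i-1}$ and contains such a path. Let $K_{ij}$ be the lexicographically first such key, and let $P_{ij}$ be the lexicographically first shortest path from $c_j$ to $c_i$ in $G[K_{ij}]$. Finally, let
\[
  S_j=S_{j-1}\cup\{c_j\}\cup\bigcup_{i<j}V(P_{ij}),\qquad X_j=Y_j\setminus S_j .
\]
Note that $|S_j|\le j^2(\rho+1)$. Unwinding the definitions gives
\begin{equation}\label{eq:flat}
  v\in X_j\iff v\notin S_j\ \text{ and }\ c_i\in\WR_\rho^{G-S_{i-1}}[v]\text{ for all }i\in[j].
\end{equation}

For $v\in X_{j-1}$, let $\gamma_j(v)$ be the $\preceq$-minimum of the ball $N_R^{G[X_{j-1}]}(v)$. Any two vertices of this ball are joined by a path of length at most $\rho$ within the ball. Hence
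\begin{equation}\label{eq:cover}
  \gamma_j(v)=c_j\quad\Longrightarrow\quad N_R^{G[X_{j-1}]}(v)\subseteq Y_j .
\end{equation}

The proof of the next lemma follows \cite{GKS17} (see also \cite[Lemma 9.2]{GS26}).

\begin{lemma}\label{lem:depth}
For every nowhere dense class $\CC$ and every $R$ there is an $\ell^*$ such that, for all $G\in\CC$ and all orders $\preceq$, every position has length at most $\ell^*$.
\end{lemma}

\begin{proof}
Take $s$ and $M$ from Theorem~\ref{thm:nd}(2) for radius $\rho$, and let $\ell^*=M(2s+2)$. The centres of a position are distinct, because each is deleted when it is chosen.

Suppose there are more than $\ell^*$ centres. Then there are a set $T$ with $|T|\le s$ and indices $i_1<\cdots<i_{2s+2}$ whose centres have pairwise distance greater than $\rho$ in $G-T$. Each of the $s+1$ paths $P_{i_1i_2},P_{i_3i_4},\ldots$ must meet $T$. But $P_{ij}$ is contained in $S_j$ and avoids $S_{i-1}$, so these paths are pairwise disjoint. This is a contradiction.
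\end{proof}

\subsection{Records}

The \emph{record} of a position $(c_1,\ldots,c_j)$ with $j\le\ell$ consists of
\begin{itemize}
\item the last centre $c_j$, if $j\ge1$;
\item for each $i<j$, the index of $c_i$ in the increasing list of $W(c_{i+1})$;
\item the keys $K_{ii'}$ for $i<i'\le j$.
\end{itemize}
The indices exist because $c_{i+1}\in Y_i$. By \eqref{eq:index}, a record has $O(\log n)+g\log\log n$ bits.

\begin{lemma}\label{lem:record}
Given the record of a position of length $j\le\ell$, the following tasks are light for all $i\le j$.
\begin{enumerate}
\item Computing $c_i$.
\item Testing membership in $S_i$.
\item Testing membership in $X_i$ and in $Y_i$.
\item Computing $\gamma_i(v)$.
\item Replacing the record by that of the parent, the first child or the next sibling in the tree of positions of length at most $\ell$, or reporting that there is none. Here children are ordered by their last centres.
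\end{enumerate}
\end{lemma}

\begin{proof}
(1) Start at $c_j$ and follow the indices, overwriting the current vertex. Each step scans $V$ and tests membership in a set $W(v)$.

(2) Loop over the centres and the paths that make up $S_i$. To generate a path, compute its two ends by (1). Then repeatedly move to the least neighbour that is closer to the target in the graph induced by the key, using Lemma~\ref{lem:dist}. This refers only to the key and the two ends, and not to any of the sets $S_{i'}$.

(3) For $X_i$, check the conditions in \eqref{eq:flat} one after another, using (1), (2) and the observation following Lemma~\ref{lem:order}. For $Y_i$, check $v\in X_{i-1}$ and one further condition of the same kind.

(4) Scan $V$, using $\preceq$ and Lemma~\ref{lem:dist} with $U=X_{i-1}$.

(5) To move to the parent, compute $c_{j-1}$ and discard the last index and the keys $K_{ij}$. To move to the child with last centre $c\in X_j$, append the index of $c_j$ in $W(c)$ and replace $c_j$ by $c$. Then find each new key by exhaustive search, using (1), (2) and Lemma~\ref{lem:dist}. To move to the next sibling, copy $c_j$ to temporary space, move to the parent, find the next vertex of $X_{j-1}$ by (3), and move to that child.

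Each item calls only earlier items and procedures from earlier sections. No item calls itself, so the nesting depth is absolute.
\end{proof}

In particular, we can traverse all positions of length at most $\ell$. So it is light to test whether a position of length $\ell+1$ exists.

\subsection{The Structures at a Position}

Let $\CA_0=\CA$. For a position of length $j\ge1$, let $\CB_j$ be the expansion of $\CA_{j-1}[Y_j]$ by the new unary relation
\[
  U_j=\{v\in Y_j:\gamma_j(v)=c_j\}.
\]
If $X_j\ne\emptyset$, list $Y_j\cap S_j$ in increasing order as $w_1,\ldots,w_s$, and let
\[
  \CA_j=\CB_j\lbag_R w_1\cdots\lbag_R w_s .
\]
This is a coloured graph with underlying graph $G[X_j]$. The structures $\CA_j$ are never written down. If $X_j=\emptyset$, then $Y_j\subseteq S_j$, so $\CB_j$ has at most $g$ vertices.

\begin{lemma}\label{lem:leaf}
Given the record of a position of length $j\le\ell$ with $X_j=\emptyset$, writing down an isomorphic copy of $\CB_j$ on $g$ bits is light.
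\end{lemma}

\begin{proof}
The vocabulary of $\CB_j$ has size at most $g$. Each of its relations is a restriction of one of the following, possibly with some arguments fixed to deleted vertices:
\begin{itemize}
\item a relation of $\CA$;
\item a relation $U_i$ with $i\le j$;
\item the set of vertices at distance at most $d\le R$ from $w_e$ in $G[Y_i\setminus\{w_1,\ldots,w_{e-1}\}]$, where $i<j$ and $w_1,w_2,\ldots$ is the increasing list of $Y_i\cap S_i$.
\end{itemize}
We refer to the deleted vertices, which include all vertices of $\CB_j$, by their indices in the increasing list of $S_j$. Each atomic fact involves at most two of them as arguments. It can be decided by Lemmas~\ref{lem:dist} and~\ref{lem:record}.
\end{proof}

\section{The Main Algorithm}\label{sec:main}

\subsection{Reduction to Connected Tuples}

Call a formula $\chi(x_1,\ldots,x_k)$ with $k\ge1$ \emph{$r$-tight} if it is $r$-local and, in every structure, all entries of a tuple satisfying it have distance at most $(k-1)r$ from the first entry. We write $[\![\,\cdot\,]\!]\in\{0,1\}$ for the truth value of a statement.

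The inclusion--exclusion in the next lemma is the one used for counting terms in \cite{GS18}. We also apply it, recursively, to the witnesses of the sentences \eqref{eq:basic}. This increases $q$, but only when $p$ decreases.

\begin{lemma}\label{lem:poly}
Let $\phi(x_1,\ldots,x_k)\in\FOp[p,q]$ with $1\le k\le q-p$, and let $r=\delta(p,q)$. One can compute
\begin{itemize}
\item formulas $\theta_1,\ldots,\theta_e\in\FOp[p-1,2q]$, each in at most $q$ variables, where $e=0$ if $p=0$,
\item $r$-tight formulas $\chi_1,\ldots,\chi_{e'}\in\FOp[p,q]$, each in at most $k$ variables, and
\item a polynomial $P$ with integer coefficients
\end{itemize}
such that for all structures $\CA$,
\[
  \#\phi(\CA)=P\bigl([\![\#\theta_1(\CA)>0]\!],\ldots,[\![\#\theta_e(\CA)>0]\!],\ \#\chi_1(\CA),\ldots,\#\chi_{e'}(\CA)\bigr).
\]
\end{lemma}

\begin{proof}
By adding conjuncts $x_i=x_i$, we may assume that all $x_i$ occur freely. Consider a graph $H$ on $[k]$ and a family $\Psi=(\psi_I)_I$ of $r$-local formulas in $\FOp[p,q]$, one for each component $I$ of $H$. Let $\nu(H,\Psi)$ be the number of tuples $\vec a$ such that $G_{\vec a,r}=H$ and $\psi_I[\vec a_I]$ holds for all $I$. Theorem~\ref{thm:GS} gives
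\[
  \#\phi(\CA)=\sum_H\sum_i\,[\![\CA\models\xi^i_H]\!]\cdot\nu\bigl(H,(\psi^i_{H,I})_I\bigr).
\]
The first factor is a polynomial in the truth values of sentences $\exists\vec y\,\theta$ of the form \eqref{eq:basic}. Each such $\theta$ has at most $k+p\le q$ free variables. Its outer distance atoms have bound at most $\delta(p,q)\le\delta(p-1,2q)$. Hence $\theta\in\FOp[p-1,2q]$.

It remains to express $\nu(H,\Psi)$ as a polynomial in counts of tight formulas. We use induction on the number of components of $H$. For each component $I$, let $\chi_I(\vec x_I)$ be the conjunction of $\psi_I$ with the distance atoms and negated distance atoms stating that $G_{\vec x,r}$ and $H$ agree on $I$. This formula belongs to $\FOp[p,q]$. It is $r$-tight, because $H[I]$ is connected. We have
\[
  \prod_I\#\chi_I(\CA)=\nu(H,\Psi)+\sum_{H'}\nu(H',\Psi').
\]
Here $H'$ ranges over the graphs $H'\ne H$ on $[k]$ with $H'[I]=H[I]$ for all $I$. The family $\Psi'$ assigns to each component $J$ of $H'$ the $r$-local formula $\bigwedge_{I\subseteq J}\psi_I$. Every such $H'$ has fewer components than $H$, and the sum is empty if $H$ is connected. This completes the induction.
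\end{proof}

\begin{lemma}\label{lem:local}
Consider a position of length $j-1$ with a non-empty arena, and let $\chi(x_1,\ldots,x_k)$ be $r$-tight with $kr\le R$. Then
\[
  \#\chi(\CA_{j-1})=\sum_{c_j\in X_{j-1}}\#\bigl(\chi\wedge U_j(x_1)\bigr)(\CB_j),
\]
where $\CB_j$ belongs to the position extended by $c_j$.
\end{lemma}

\begin{proof}
Group the tuples $\vec a$ according to $c_j=\gamma_j(a_1)$. Suppose that $\vec a$ satisfies $\chi$ in $\CA_{j-1}$ or in $\CA_{j-1}[Y_j]$. By tightness, the $r$-neighbourhood of $\vec a$ in $\CA_{j-1}$ lies within distance $kr\le R$ of $a_1$. By \eqref{eq:cover}, it is contained in $Y_j$. So this neighbourhood is the same in both structures, and by locality $\vec a$ satisfies $\chi$ in both.
\end{proof}

\subsection{Counting Modulo a Prime}

Let the input formula $\phi(x_1,\ldots,x_k)$ have quantifier rank $p_0$. Set
\[
  q_0=p_0+k+1,\qquad q^*=2^{p_0}q_0,\qquad R=q^*\cdot\delta(p_0,q^*).
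\]
Then $\phi\in\FOp[p_0,q_0]$. Call the pairs $(p_0-i,2^iq_0)$, for $0\le i\le p_0$, \emph{relevant}. Every relevant pair $(p,q)$ satisfies $p<q\le q^*$ and $q\cdot\delta(p,q)\le R$. Observe that $R$ does not depend on $\ell$.

\begin{lemma}\label{lem:count}
Suppose that a good seed for the value of $t$ in \eqref{eq:t} is stored, and that no position has length $\ell+1$. Then computing $\#\phi(\CA)$ modulo a given prime with $g\log\log n$ bits is light, with parameters $\phi$ and $\ell$.
\end{lemma}

\begin{proof}
We describe a recursive procedure $\textsc{Count}(\psi,p,q,\pi)$. Here $(p,q)$ is relevant, $\psi(\vec x)\in\FOp[p,q]$ with $|\vec x|\le q-p$, and $\pi$ is a prime.

There is \emph{one} record, shared by all calls. At the start of a call it describes a position with a non-empty arena, say of length $j-1$, and $\psi$ is a formula in the vocabulary of $\CA_{j-1}$. The call returns $\#\psi(\CA_{j-1})\bmod\pi$ and leaves the record as it found it.

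Every count that occurs is at most $n^{q^*}$. By \eqref{eq:prime}, we can therefore test whether a count is positive by calling $\textsc{Count}$ for each of the first $q^*\lceil\log n\rceil+1$ primes. We call this a \emph{positivity test}.

\medskip\noindent
\textit{Case 1: $\vec x$ is empty.} Return the result of a positivity test for the formula $\psi\wedge x=x$ in one variable. This formula belongs to $\FOp[p,q]$ because $p<q$.

\medskip\noindent
\textit{Case 2: $\vec x$ is not empty.} Apply Lemma~\ref{lem:poly} to $\psi$. For each of the formulas $\theta_i$, run a positivity test at the current position with the relevant pair $(p-1,2q)$.

For each of the tight formulas $\chi$, compute the sum in Lemma~\ref{lem:local} modulo $\pi$. To do so, move the record through the children of the current position by Lemma~\ref{lem:record}(5), and move it back at the end. At each child, compute the summand as follows.
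\begin{itemize}
\item If $X_j=\emptyset$, write down $\CB_j$ by Lemma~\ref{lem:leaf} and count by brute force.
\item Otherwise apply Lemma~\ref{lem:removal} $s$ times, where $s=|Y_j\cap S_j|$. This expresses the summand as a sum of terms $\#\psi'(\CA_j)$ with $\psi'\in\FOp[p,q]$, each in at most $q-p$ variables. Call $\textsc{Count}(\psi',p,q,\pi)$ for each term.
\end{itemize}
Finally, evaluate the polynomial $P$ modulo $\pi$.

\medskip
Each recursive call made in Case~2 either decreases $p$, or keeps $p$ and lengthens the position. Each call made in Case~1 leads to Case~2. Hence the recursion depth is at most $2(p_0+\ell+1)$. Correctness follows by induction from Lemmas~\ref{lem:removal}, \ref{lem:poly} and~\ref{lem:local}.

It remains to bound the space. The formulas and polynomials that occur arise from $\phi$ by at most $g$ computable transformations. These depend on the input graph only through the numbers $s\le\ell^2(\rho+1)$. So they can be computed and stored in $g$ bits.

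A stack frame holds such formulas, together with at most $g$ primes, residues and loop counters of $g\log\log n$ bits each. It holds no vertex, because the loop variable $c_j$ is part of the shared record. The whole stack therefore has $g\log\log n$ bits.

Besides the stack, we store the seed and the record. All remaining work is done by the light procedures of Section~\ref{sec:game}, and none of these is active during a recursive call of $\textsc{Count}$. The total is $O(\log n)+g\log\log n$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}
First let $\CA$ be a coloured graph. We ignore all colours that do not occur in $\phi$. Inputs with $n<4$ are handled by brute force. Otherwise, for $\ell=1,\ldots,n$, we make the following attempt.
\begin{enumerate}
\item Define $t$ by \eqref{eq:t} and search for a good seed. If there is none, the attempt fails.
\item Test whether a position of length $\ell+1$ exists. If so, the attempt fails.
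\item Output $\#\phi(\CA)$ and stop.
\end{enumerate}
If all attempts fail, we evaluate $\phi$ by brute force.

In step (3), the number $\#\phi(\CA)\le n^k$ is determined by its residues modulo the first $k\lceil\log n\rceil+1$ primes. Chiu, Davida, and Litow \cite{CDL01} showed that such a list of residues can be converted to binary in space logarithmic in the length of the list. We run their algorithm and recompute each residue on demand by Lemma~\ref{lem:count}. Thus every attempt is light, and the output is correct for every input.

Now suppose that $G$ belongs to a nowhere dense class. Let $\ell^*$ be given by Lemma~\ref{lem:depth} for the value of $R$ determined by $\phi$. Let $t^*$ be the corresponding value of $t$. By Theorem~\ref{thm:nd}(1), there is an $n_0\ge\ell^*$ such that
\[
  \wcol_{2^{5t^*}}(G)\le n^{1/(8t^*)}\qquad\text{whenever }n\ge n_0 .
\]
If $n\ge n_0$, then Lemmas~\ref{lem:seed} and~\ref{lem:depth} show that some attempt with $\ell\le\ell^*$ succeeds. The space used is then $O(\log n)+g\log\log n$, where $g$ depends only on $\phi$ and $\ell^*$. Since $g\log\log n\le2g\sqrt{\log n}\le\log n+g^2$, this is a bound of the required form. If $n<n_0$, the space is bounded in terms of $\phi$ and $n_0$. For effectively nowhere dense classes, $\ell^*$ and $n_0$ are computable from $\phi$.

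Finally, let $\CA$ be an arbitrary relational structure. Discard the relations that do not occur in $\phi$, and encode the rest as a coloured graph $\CA'$ with the same nullary relations. Its vertices are the elements of $\CA$, marked by a colour, together with the following. For each tuple $\vec a$ in a relation $E$ of positive arity, there is a vertex $(E,\vec a)$ coloured $E$. For each position $i$ of this tuple, there is a vertex $(E,\vec a,i)$ coloured $i$ and adjacent to $(E,\vec a)$ and to $a_i$.

The graph $\CA'$ has $O(N)$ vertices and can be read off the input in space $O(\log N+|\phi|)$. Translating the atoms of $\phi$ and restricting all its variables to elements gives a formula $\phi'$ with $\#\phi'(\CA')=\#\phi(\CA)$.

The new vertices have degree at most $|\phi|+2$. So in a subdivision of $K_s$ in $\CA'$ with $s>|\phi|+3$, all branch vertices are elements of $\CA$. Omitting the new vertices from its paths yields a subdivision of $K_s$ in the Gaifman graph of $\CA$, with paths that are no longer than before. Hence, for each value of $|\phi|$, the graphs $\CA'$ with $\CA\in\CC$ form a nowhere dense class, and effectively so if $\CC$ is effectively nowhere dense.

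Running the algorithm above on $\CA'$ and $\phi'$ adds one more level of nesting. This completes the proof of Theorem~\ref{thm:main}.
\end{proof}

\section{Conclusions}\label{sec:concl}

On nowhere dense classes, first-order model checking and counting need only logarithmic space, with a leading constant that is independent of the formula and the class. For subgraph-closed classes, the limit of tractability in logarithmic space therefore coincides with that of fixed-parameter tractability, under the usual hardness assumption.

Two questions remain open. First, our algorithm does not retain the almost linear running time of \cite{GKS17}. Its time exponent is an absolute constant, but a large one, and we do not know whether almost linear time and small space can be achieved together. Second, we have not obtained the space bound for monadically stable or monadically dependent classes. Our keys describe how a path \emph{avoids} earlier vertices without referring to those vertices. In dense graphs one would need similarly short descriptions of \emph{adjacency} to earlier vertices. An extension to monadically dependent classes would strengthen the theorem of \cite{DMT26} in the same way as Theorem~\ref{thm:main} strengthens the fixed-parameter tractability result of \cite{GKS17}.

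\end{document}
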